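\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^2}
\newcommand{\hx}{\hat{\bf x}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\X}{{\mathcal X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title[Monotonicity of the density]{Monotonicity of the one-electron
density of helium and of bosonic atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the ground state density $\rho$ of helium, and more
generally of every two-electron or bosonic atom, is a strictly
decreasing function of the distance to the nucleus. More precisely,
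$\rho'(r)<-2\sqrt{\varepsilon}\,\rho(r)$ for all $r>0$, where
$\varepsilon$ is the ionization energy. This holds for every particle
number $N\ge2$ and every nuclear charge for which a ground state
exists, and the constant is optimal. We also prove that the density of
helium is strictly convex.
\end{abstract}

\maketitle

\section{Introduction and results}
Fournais, M. Hoffmann-Ostenhof and S\o rensen \cite{FHS} proved that
the spherically averaged density of an atom has a third derivative at
the nucleus. Together with \cite{Kato,AHP}, their result shows that for
a ground state the first three derivatives there alternate in sign.
Behind these local statements lies a global question: is the
spherically averaged ground state density a decreasing function on all
of $(0,\infty)$? Numerical evidence for this has been available for
fifty years \cite{WPS}, and convexity has also been studied numerically
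\cite{ADG}. M. and T. Hoffmann-Ostenhof and S\o rensen \cite{AHP} list
monotonicity as an open problem, and point out that it is unknown even
in the bosonic case, for instance for helium.

Previous rigorous results concern the two ends of the half-line. The
density decreases near the nucleus \cite{Kato,AHP}. It is decreasing
and convex outside a ball whose radius depends on the nuclear charge
and the ionization energy \cite{HH}, and Goto \cite{Goto2} has recently
shown that its logarithmic derivative converges at infinity. Global
monotonicity is known for closed shells of non-interacting electrons
\cite{March}, and under an unproved hypothesis on the effective
potential of density functional theory \cite{AP}. In this paper we
settle the bosonic case completely, with a sharp rate
(Theorem~\ref{thm:1}). We also prove convexity for a class of atoms
that contains helium (Theorem~\ref{thm:2}).

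To state the results, let $Z>0$ and consider the operator
\begin{equation}\label{eq:H}
  H_N=\sum_{j=1}^N\Big(-\Delta_j-\frac{Z}{|x_j|}\Big)
  +\sum_{1\le i<j\le N}\frac{1}{|x_i-x_j|}=-\Delta+V
\end{equation}
on $L^2(\R^{3N})$, with domain $W^{2,2}(\R^{3N})$. Put
\begin{equation}
  E_N=\inf\sigma(H_N),\qquad E_0=0,\qquad \varepsilon=E_{N-1}-E_N .
\end{equation}
By the HVZ theorem \cite[Theorem XIII.17]{RS}, $\varepsilon\ge0$, and
$E_N$ is an eigenvalue if $\varepsilon>0$. This is so whenever $Z>N-1$.

If $E_N$ is an eigenvalue, it is simple and has a strictly positive
normalized eigenfunction $\psi$ \cite[Section XIII.12]{RS}, the
{\bf ground state}. It is invariant under rotations and under
permutations of the particles, so it is also the bosonic ground state.
For $N=2$ it is the spatial part of the physical (spin singlet) ground
state. With $x=x_1$ and $\hx=(x_2,\dots,x_N)$, the
{\bf one-electron density} is
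\begin{equation}
  \rho(x)=N\int_{\R^{3N-3}}\psi(x,\hx)^2\,d\hx .
\end{equation}
It is radial, so we write $\rho(r)$ with $r=|x|$; the function
$\widetilde\rho$ of \cite{FHS} is $4\pi\rho$. It is continuous on
$[0,\infty)$ and real analytic on $(0,\infty)$ \cite{Ark}.

\begin{thm}\label{thm:1}
Let $N\ge2$ and $Z>0$, and assume that $E_N$ is an eigenvalue of $H_N$.
Then
\begin{equation}\label{eq:main}
  \rho'(r)<-2\sqrt{\varepsilon}\,\rho(r)\quad\text{for all } r>0 .
\end{equation}
In particular, $\rho$ is strictly decreasing on $[0,\infty)$.
\end{thm}

\begin{thm}\label{thm:2}
Assume that $N=2$ and $Z\ge2$, or that $N\ge3$ and $Z\ge3(N-1)$. Then
$\rho''(r)>0$ for all $r>0$.
\end{thm}

\begin{rem}
For $N=1$ one has $\varepsilon=Z^2/4$ and $\rho(r)=\rho(0)e^{-Zr}$, so
the two sides of \eqref{eq:main} are equal. If $E_N<E_{N-1}<E_{N-2}$,
for instance if $Z>N-1$, then $r^{-1}\ln\rho(r)\to-2\sqrt\varepsilon$
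as $r\to\infty$ \cite{AHOM,Goto1}. The constant in \eqref{eq:main} is
therefore optimal for each such atom.
\end{rem}

\begin{rem}
Theorem~\ref{thm:1} includes negative ions such as H$^-$, and ground
states at threshold ($\varepsilon=0$). No decay assumption on $\psi$ is
needed. The proofs use trial functions without permutation symmetry.
They do not apply to $N\ge3$ electrons subject to the Pauli principle,
and in that case monotonicity remains open. We also do not know whether
the restriction on $Z$ in Theorem~\ref{thm:2} is necessary.
\end{rem}

Theorem~\ref{thm:1} is a consequence of the next proposition. It says
that the energy cannot be lowered by excluding one particle from a ball
around the nucleus, even if the boundary condition is an attractive
Robin condition.

\begin{prop}\label{prop:ext}
Let $N\ge2$, $Z>0$, $R>0$, and $\gamma=\sqrt\varepsilon$. For every real
$u\in W^{1,2}(\R^{3N})$,
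\begin{equation}\label{eq:ext}
\begin{split}
  \E_R(u):={}&\int_{|x|>R}\big(|\nabla u|^2+(V-E_N)u^2\big)\,dx\,d\hx\\
  &-\gamma\int_{|x|=R}u^2\,dS(x)\,d\hx\ \ge\ 0 .
\end{split}
\end{equation}
The inequality is strict if $u\neq0$ almost everywhere.
\end{prop}

The obstacle to \eqref{eq:ext} is that $V$ is not monotone in $|x|$:
moving a particle inwards may bring it closer to another one. We
therefore move the probability density $u^2$ from the sphere $|x|=s$ to
a smaller sphere $|x|=r$, and at the same time spread it with the
Poisson kernel. (For $\gamma=0$ the radii are related by
$s^2=r^2+R^2$.) This fills the ball, preserves the nuclear attraction
and lowers the repulsion. The main work is to show that it does not
raise the kinetic energy.

Theorem~\ref{thm:1} also gives explicit pointwise bounds. The first of
them bounds the quantity in terms of which the estimates of \cite{FHS}
are expressed.

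\begin{cor}
Under the assumptions of Theorem~\ref{thm:1}, for all $r>0$,
\[
  \rho(0)\ge\frac{N\varepsilon^{3/2}}{\pi},\qquad
  \rho(r)\le\rho(0)e^{-2\sqrt\varepsilon\,r},\qquad
  \rho(r)\le\frac{Ne^{-2\sqrt\varepsilon\,r}}
  {\int_{|x|<r}e^{-2\sqrt\varepsilon\,|x|}\,dx}.
\]
\end{cor}
\begin{proof}
The function $e^{2\sqrt\varepsilon\,r}\rho(r)$ is decreasing, and
$\int_{\R^3}\rho=N$.
\end{proof}

The paper is organized as follows. In Section~\ref{sec:2} we prove
Theorem~\ref{thm:1} and Proposition~\ref{prop:ext}, assuming the bound
on the kinetic energy. That bound is proved in Section~\ref{sec:3},
with the help of a Hardy inequality from Appendix~\ref{app:A}.
Theorem~\ref{thm:2} is proved in Section~\ref{sec:4}.

\section{Proof of Theorem~\ref{thm:1}}\label{sec:2}
Since $\psi\in W^{2,2}(\R^{3N})$ and $H_N\psi=E_N\psi$, Green's formula
gives
\[
  \E_R(\psi)=-\int_{|x|=R}\psi\,(\partial_r\psi+\gamma\psi)\,dS\,d\hx
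  =-\frac{2\pi R^2}{N}\big(\rho'(R)+2\gamma\rho(R)\big).
\]
As $\psi>0$, Theorem~\ref{thm:1} follows from
Proposition~\ref{prop:ext}, to which we now turn.

\subsection{The map $\T$}
From now on $d\omega$ is the rotation invariant {\it probability}
measure on $\Sp$. Let $\Lambda$ be the operator that acts as
multiplication by $\ell$ on spherical harmonics of degree $\ell$, and
let $P_\lambda=\lambda^\Lambda$ for $0<\lambda\le1$. For $\lambda<1$,
\begin{equation}\label{eq:Poisson}
  (P_\lambda g)(\omega)=\int_{\Sp}
  \frac{1-\lambda^2}{|\lambda\omega-\omega_*|^3}\,g(\omega_*)\,d\omega_* .
\end{equation}
This kernel is positive and symmetric, and $P_\lambda1=1$. We shall use
the following classical fact.

\begin{lemma}\label{lem:Coulomb}
Let $0<r<s$ and $U(x)=|x-y|^{-1}$, where $|y|\ne r$. Then
\begin{equation}\label{eq:Coulomb}
  U(s\omega)-\frac rs\,P_{r/s}\big[U(r\,\cdot)\big](\omega)
\end{equation}
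is zero if $|y|<r$, and strictly positive if $|y|>r$.
\end{lemma}
\begin{proof}
As a function of $x=s\omega$, the subtracted term is harmonic for
$|x|>r$, tends to zero at infinity, and equals $U$ on $|x|=r$. If
$|y|<r$ it is therefore equal to $U$. If $|y|>r$, then
\eqref{eq:Coulomb} is $4\pi$ times the Dirichlet Green function of
$\{|x|>r\}$.
\end{proof}

Fix $R>0$ and $\gamma\ge0$, and put
\[
  dm(x)=e^{-2\gamma|x|}\,dx,\qquad
  \Theta(r)=\int_0^r\frac{t\,dt}{1+2\gamma t},\qquad
  c=e^{-4\gamma^2\Theta(R)} .
\]
Let $r\in(0,\infty)$ and $s\in(R,\infty)$ be related by
\begin{equation}\label{eq:rs}
  \Theta(s)=\Theta(r)+\Theta(R).
\end{equation}
This is a diffeomorphism between the two intervals, and $r<s$.
Differentiation shows that
$(1+2\gamma r)e^{-2\gamma r}=e^{-4\gamma^2\Theta(r)}$. Hence
$re^{-2\gamma r}dr=e^{-4\gamma^2\Theta}d\Theta$, and
\begin{equation}\label{eq:Jac}
  c\,re^{-2\gamma r}\,dr=se^{-2\gamma s}\,ds .
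\end{equation}
For a continuous function $G$ on $\{|x|\ge R\}$ we define a function on
$\R^3\setminus\{0\}$ by
\begin{equation}
  (\T G)(r\omega)=c\,P_{r/s}\big[G(s\,\cdot)\big](\omega).
\end{equation}
By \eqref{eq:Jac} and the symmetry of $P_\lambda$, for $G\ge0$ and
measurable $U\ge0$,
\begin{equation}\label{eq:dual}
  \int_{\R^3}U\,\T G\,dm
  =\int_{|x|>R}\frac rs\,P_{r/s}\big[U(r\,\cdot)\big](\omega)\,G(x)\,dm(x).
\end{equation}
On the right, $x=s\omega$ and $r$ is given by \eqref{eq:rs}. The
following bound is proved in Section~\ref{sec:3}.

\begin{prop}\label{prop:kin}
If $G$ is smooth and strictly positive, then
\[
  \int_{\R^3}\big|\nabla\sqrt{\T G}\big|^2\,dm
  \le\int_{|x|>R}\big|\nabla\sqrt G\big|^2\,dm .
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:ext}}
Let $W(x,\hx)=\sum_{j=2}^N|x-x_j|^{-1}$, and let $b\ge0$ be the
quadratic form of $H_{N-1}-E_{N-1}$, acting in the variable $\hx$.
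Assume first that $u=e^{-\gamma|x|}\varphi$ with
$\varphi\in C_0^\infty(\R^{3N})$. We have
\[
  e^{-2\gamma|x|}|\nabla_x\varphi|^2
  =|\nabla_xu|^2+\gamma^2u^2+\gamma\,\partial_r(u^2).
\]
Integrating the last term by parts, and using $\gamma^2=E_{N-1}-E_N$,
we obtain
\begin{equation}\label{eq:form}
\begin{split}
  \E_R(u)={}&\int_{|x|>R}\int\Big[|\nabla_x\varphi|^2
  +\Big(\frac{2\gamma-Z}{|x|}+W\Big)\varphi^2\Big]\,d\hx\,dm(x)\\
  &+\int_{|x|>R}b\big(\varphi(x,\cdot)\big)\,dm(x).
\end{split}
\end{equation}
The same formula holds for $R=0$ and compactly supported
$\varphi\in W^{1,2}(\R^{3N})$. Here $\E_0$ is the form of $H_N-E_N$, so
$\E_0\ge0$.

Let $\T$ act in the variable $x$, and define
\[
  v=\sqrt{\T(\varphi^2)},\qquad
  v_\tau=\sqrt{\T(\varphi^2+\tau)}-\sqrt{c\tau}\quad(\tau>0).
\]
The functions $v_\tau$ are smooth for $x\neq0$, bounded, and supported
in a fixed compact set, and $v_\tau\to v$ uniformly as
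$\tau\downarrow0$. By Proposition~\ref{prop:kin}, for each $\hx$,
\begin{equation}\label{eq:k1}
  \int_{\R^3}|\nabla_xv_\tau|^2\,dm\le\int_{|x|>R}|\nabla_x\varphi|^2\,dm .
\end{equation}
The Cauchy--Schwarz inequality gives
$|\nabla_{\hx}v_\tau|^2\le\T(|\nabla_{\hx}\varphi|^2)$, as in the
Hoffmann-Ostenhof inequality \cite{HH}. So by \eqref{eq:dual} with
$U=1$,
\begin{equation}\label{eq:k2}
  \int_{\R^3}|\nabla_{\hx}v_\tau|^2\,dm
  \le\int_{|x|>R}\frac rs\,|\nabla_{\hx}\varphi|^2\,dm .
\end{equation}
The set $\{x=0\}$ has codimension three, so it is removable for
$W^{1,2}$. Thus the $v_\tau$ are bounded in $W^{1,2}(\R^{3N})$. It
follows that $v\in W^{1,2}(\R^{3N})$, and that \eqref{eq:k1} and
\eqref{eq:k2}, integrated over $\hx$, hold for $v$.

We compare the terms of $\E_0(e^{-\gamma|x|}v)$ with those in
\eqref{eq:form}. The first term is controlled by \eqref{eq:k1}. By
\eqref{eq:dual} with $U=|x|^{-1}$, the terms containing $2\gamma-Z$ are
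equal. Let $d(x,y)\ge0$ denote the quantity \eqref{eq:Coulomb}, with
$x=s\omega$ and $r$ given by \eqref{eq:rs}. Then \eqref{eq:dual} gives
\[
  \int_{\R^3}Wv^2\,dm
  =\int_{|x|>R}\Big(W-\sum_{j=2}^Nd(x,x_j)\Big)\varphi^2\,dm .
\]
Finally, the potential in $b$ does not depend on $x$. Hence
\eqref{eq:k2} and \eqref{eq:dual} with $U=1$ yield
\begin{align*}
  \int_{\R^3}b\big(v(x,\cdot)\big)\,dm
  &\le\int_{|x|>R}\frac rs\,b\big(\varphi(x,\cdot)\big)\,dm\\
  &\le\int_{|x|>R}b\big(\varphi(x,\cdot)\big)\,dm ,
\end{align*}
where the last step uses $b\ge0$ and $r<s$. Adding up, and using
$\E_0(e^{-\gamma|x|}v)\ge0$, we find
\begin{equation}\label{eq:gap}
  \E_R(u)\ge\sum_{j=2}^N\int_{|x|>R}d(x,x_j)\,u^2\,dx\,d\hx .
\end{equation}

The functions $u$ considered so far are dense in $W^{1,2}(\R^{3N})$,
and $\E_R$ is continuous on this space by Hardy's inequality and the
trace theorem. By Fatou's lemma, \eqref{eq:gap} holds for all real
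$u\in W^{1,2}(\R^{3N})$. Since $d(x,y)>0$ for $|y|>|x|>R$, the
proposition follows. \qed

\section{Study of the kinetic energy}\label{sec:3}
For a function $u$ on $\Sp$ we write $u=u(\omega)$ and
$u_*=u(\omega_*)$. Let
\[
  k=k(\omega,\omega_*)=2|\omega-\omega_*|^{-3}.
\]
On smooth functions, $\Lambda=\lim_{\lambda\uparrow1}(1-P_\lambda)/(1-\lambda)$.
Since $|\lambda\omega-\omega_*|^2\ge\lambda|\omega-\omega_*|^2$,
\eqref{eq:Poisson} and dominated convergence give
\begin{align}
  \int u\,\Lambda v\,d\omega
  &=\frac12\iint k\,(u-u_*)(v-v_*)\,d\omega\,d\omega_*,\label{eq:Dir}\\
  \Gamma(u):=2u\Lambda u-\Lambda(u^2)&=\int k\,(u-u_*)^2\,d\omega_* .
  \label{eq:Gamma}
\end{align}
For vector valued $u$ we let $\Gamma(u)$ be the sum over the
components. For functions on the sphere, $\nabla$ is the tangential
gradient and $L=\omega\times\nabla$. The components of $L$ generate
rotations, so they commute with $\Lambda$, and $|Lu|=|\nabla u|$.

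Proposition~\ref{prop:kin} rests on the following inequality.

\begin{prop}\label{prop:sphere}
Let $f,p\in C^\infty(\Sp)$ be real, and let $g=e^{2f}$. Then
\begin{equation}\label{eq:sphere}
  2\int p\,\Lambda g\,d\omega+\int g\,|Lf|^2\,d\omega
  \le\int g\,\big[\Gamma(Lf)+\Gamma(p)+3p^2\big]\,d\omega .
\end{equation}
\end{prop}

\begin{rem}
Differentiating the Fisher information along a Markov semigroup, as we
do next, is the method of Bakry and \'Emery \cite{BE}. Imbert,
Silvestre and Villani \cite{ISV} applied it to jump processes on the
sphere in their work on the Boltzmann equation. They compare
$\int g\,\Gamma(Lf)$ with $\iint k\,(g-g_*)^2/(g+g_*)$ for even
functions $g$, and a variant of the latter expression appears in
\eqref{eq:step1}. Our $g$ has no symmetry, and the spherical harmonics
of degree one are the delicate ones.
\end{rem}

\subsection{Proof of Proposition~\ref{prop:kin}}
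Put
\[
  \nu(t)=\frac1{t\,\Theta'(t)}=\frac{1+2\gamma t}{t^2},\qquad
  \sigma(t)=-\frac{t\nu'(t)}{\nu(t)}=\frac{2+2\gamma t}{1+2\gamma t}\in(1,2].
\]
For fixed $s>R$ and $0<t\le s$, define smooth functions on $\Sp$ by
\begin{align*}
  g_t&=P_{t/s}\big[G(s\,\cdot)\big]>0,\\
  j_t&=\Lambda g_t+\frac{\nu(s)}{\nu(t)}\,
  P_{t/s}\big[(s\partial_s-\Lambda)G(s\,\cdot)\big],
\end{align*}
and let
\[
  K_s(t)=\frac1t\int\frac{j_t^2+|Lg_t|^2}{4g_t}\,d\omega .
\]
At $t=s$ we have $g_s=G(s\,\cdot)$ and $j_s=s\partial_sG(s\,\cdot)$. If
$r$ is related to $s$ by \eqref{eq:rs}, then
$(r/s)\,ds/dr=\nu(s)/\nu(r)$, and the chain rule gives
\[
  (\T G)(r\,\cdot)=c\,g_r,\qquad r\partial_r(\T G)(r\,\cdot)=c\,j_r .
\]
Consequently, by \eqref{eq:Jac},
\begin{align*}
  \int_{\R^3}\big|\nabla\sqrt{\T G}\big|^2dm
  &=4\pi\int_R^\infty K_s(r)\,se^{-2\gamma s}\,ds,\\
  \int_{|x|>R}\big|\nabla\sqrt G\big|^2dm
  &=4\pi\int_R^\infty K_s(s)\,se^{-2\gamma s}\,ds .
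\end{align*}
It suffices to show that $K_s$ is non-decreasing on $(0,s]$.

We drop the index $t$ and write $g=e^{2f}$ and $j=2gp$. The definitions
imply
\[
  t\partial_tg=\Lambda g,\qquad t\partial_tLg=\Lambda Lg,\qquad
  t\partial_tj=\Lambda j+\sigma(j-\Lambda g).
\]
Using the symmetry of $\Lambda$, we get
\begin{align*}
  t\partial_t\int\frac{j^2}{4g}\,d\omega
  &=\int\big[p\,\Lambda(2gp)+\sigma p\,(2gp-\Lambda g)-p^2\Lambda g\big]\,d\omega\\
  &=\int g\,\big[\Gamma(p)+2\sigma p^2\big]\,d\omega
  -\sigma\int p\,\Lambda g\,d\omega .
\end{align*}
In the same way,
$t\partial_t\int|Lg|^2/(4g)\,d\omega=\int g\,\Gamma(Lf)\,d\omega$.
Therefore
\begin{align*}
  t^2K_s'(t)={}&\int g\,\big[\Gamma(Lf)-|Lf|^2+\Gamma(p)+(2\sigma-1)p^2\big]\,d\omega\\
  &-\sigma\int p\,\Lambda g\,d\omega .
\end{align*}
Now apply \eqref{eq:sphere} with $\sigma p/2$ in place of $p$. This
gives
\[
  t^2K_s'(t)\ge\frac14\int g\,\big[(4-\sigma^2)\Gamma(p)
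  +(3\sigma-2)(2-\sigma)p^2\big]\,d\omega\ge0,
\]
since $1<\sigma\le2$. \qed

\subsection{Proof of Proposition~\ref{prop:sphere}}
Let $\vartheta$ be the angle between $\omega$ and $\omega_*$, and let
\[
  z=\tfrac12|\omega-\omega_*|=\sin(\vartheta/2)\in[0,1].
\]
For fixed $\omega$, with $\alpha$ the azimuthal angle of $\omega_*$
around $\omega$,
\begin{equation}\label{eq:coord}
  d\omega_*=2z\,dz\,\frac{d\alpha}{2\pi},\qquad
  k\,d\omega_*=\frac{dz}{2z^2}\,\frac{d\alpha}{2\pi},\qquad
  \sin^2\vartheta=4z^2(1-z^2).
\end{equation}
Put $\delta=f-f_*$. Then
\begin{equation}\label{eq:tanh}
  g-g_*=(g+g_*)\tanh\delta,\qquad
  \frac{4gg_*}{g+g_*}=\frac{g+g_*}{\cosh^2\delta}.
\end{equation}
We omit $d\omega$ and $d\omega_*$ where no confusion can arise. The
first two steps reduce \eqref{eq:sphere} to a pointwise inequality that
is quadratic in $f$. The third step proves that inequality.

\subsection*{\bf Elimination of $p$.}
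Let $a=2z^2/(3-2z^2)$. Then $0\le a\le2$,
$(1+a)^{-1}=1-\frac23z^2$, and
\[
  \int k\,a\,d\omega_*=\int_0^1\frac{dz}{3-2z^2}\le\frac12\ln3<\frac34 .
\]
Since $gg_*(p-p_*)^2\le(g+g_*)(gp^2+g_*p_*^2)$, it follows that
\[
  \frac12\iint k\,a\,\frac{g+g_*}{\cosh^2\delta}\,(p-p_*)^2
  \le2\iint k\,a\,(gp^2+g_*p_*^2)\le3\int gp^2 .
\]
Together with \eqref{eq:Dir}, \eqref{eq:Gamma} and \eqref{eq:tanh},
this shows that
\[
  S:=2\int p\,\Lambda g-\int g\,\big[\Gamma(p)+3p^2\big]
\]
is at most
\[
  \frac12\iint k\,(g+g_*)\Big[2(p-p_*)\tanh\delta
  -\Big(1+\frac{a}{\cosh^2\delta}\Big)(p-p_*)^2\Big].
\]
Maximizing the bracket over $p-p_*$ gives
\begin{equation}\label{eq:step1}
  S\le\frac12\iint k\,(g+g_*)\,\frac{\sinh^2\delta}{1+a+\sinh^2\delta}.
\end{equation}
Comparison of power series shows that
$\delta^{-1}\sinh\delta\le e^{\delta^2/6}$. Hence
$(\sinh\delta)^{-2}\ge\delta^{-2}-\frac13$. As $1+a\le3$, this implies
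$(1+a)(\sinh\delta)^{-2}+1\ge(1+a)\delta^{-2}$. So the fraction in
\eqref{eq:step1} is at most $\delta^2/(1+a)$, and
\begin{equation}\label{eq:S}
  S\le\frac12\iint k\,\big(1-\tfrac23z^2\big)(g+g_*)\,\delta^2 .
\end{equation}

\subsection*{\bf An integration by parts.}
Let
\[
  \mu(z)=\frac12+\frac23z^2,\qquad
  \chi(z)=\int_z^1\frac{\mu(t)}{t^2}\,dt=(1-z)\Big(\frac1{2z}+\frac23\Big).
\]
Let $X(\omega,\omega_*)$ be the tangent vector at $\omega$ that points
towards $\omega_*$ and has length $\chi(z)/\sin\vartheta$. For fixed
$\omega_*$ this is a smooth vector field on $\Sp\setminus\{\omega_*\}$,
vanishing at $-\omega_*$, and
\[
  \operatorname{div}_\omega X=-\frac1{\sin\vartheta}\,
  \frac{d\chi}{d\vartheta}=k\mu .
\]
Define, by an absolutely convergent integral,
\[
  (\X f)(\omega)=\int X(\omega,\omega_*)\,(f_*-f)\,d\omega_* .
\]
For $\tau>0$ we have $\int_{\vartheta>\tau}X\,d\omega_*=0$ by symmetry.
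The divergence theorem gives
\[
  \int_{\vartheta>\tau}\nabla g\cdot X\,d\omega
  =-\int_{\vartheta>\tau}k\mu\,(g-g_*)\,d\omega+O(\tau),
\]
uniformly in $\omega_*$. Indeed, on the circle $\vartheta=\tau$ the
normal component of $X$ is constant, its flux is $O(\tau^{-1})$, and
the mean of $g-g_*$ is $O(\tau^2)$. Multiply by $f_*$, integrate over
$\omega_*$, symmetrize, and let $\tau\downarrow0$. The result is
\[
  \int\nabla g\cdot\X f=\frac12\iint k\mu\,(g-g_*)\,\delta .
\]
Since $\nabla g=2g\nabla f$ and $\delta\tanh\delta\le\delta^2$, we
conclude that
\[
  2\int g\,\nabla f\cdot\X f\le\frac12\iint k\mu\,(g+g_*)\,\delta^2 .
\]
Adding \eqref{eq:S}, we obtain
\[
  S+2\int g\,\nabla f\cdot\X f\le\frac32\int g\,\Gamma(f).
\]
Thus \eqref{eq:sphere} follows if we show that, at every point of
$\Sp$,
\begin{equation}\label{eq:point}
  D:=\Gamma(Lf)-\frac32\Gamma(f)+2\nabla f\cdot\X f-|\nabla f|^2\ge0 .
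\end{equation}

\subsection*{\bf The pointwise inequality.}
After a rotation and the subtraction of a constant, we may assume that
the point is $e_3$, that $f(e_3)=0$, and that $\nabla f(e_3)=\kappa e_1$.
Write
\[
  f(\omega_*)=\kappa\,e_1\cdot\omega_*+h(\omega_*),\qquad
  e_1\cdot\omega_*=\sin\vartheta\cos\alpha,
\]
so that $h$ and $\nabla h$ vanish at $e_3$. Let $F\cos\alpha$ be the
term proportional to $\cos\alpha$ in the Fourier series of $h$ in
$\alpha$, and write $F=\eta(z)\sin\vartheta$. We claim that at $e_3$,
\begin{align}
  \Gamma(f)&=\frac23\kappa^2+2\kappa\int_0^1(1-z^2)\eta\,dz
  +\int k\,h^2\,d\omega_*,\label{eq:e1}\\
  2\nabla f\cdot\X f&=\frac{13}{18}\kappa^2
  +\kappa\int_0^1(1-z)\big(1+\tfrac43z\big)\eta\,dz,\label{eq:e2}\\
  \Gamma(Lf)&=\frac43\kappa^2+\kappa\int_0^1(1-z^2)\eta\,dz
  +\int k\,|\nabla h|^2\,d\omega_* .\label{eq:e3}
\end{align}

Formula \eqref{eq:e1} is immediate from \eqref{eq:coord}. Since
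$e_1\cdot X=\chi\cos\alpha/\sin\vartheta$, the left side of
\eqref{eq:e2} equals $\kappa\int_0^12z\chi\,(\kappa+\eta)\,dz$, which
is the right side. For \eqref{eq:e3}, note that
\[
  Lf(\omega_*)-Lf(e_3)=\kappa\,(\omega_*-e_3)\times e_1+\omega_*\times\nabla h .
\]
The squared length of $(\omega_*-e_3)\times e_1$ is
$4z^2-\sin^2\vartheta\cos^2\alpha$. Its integral against
$k\,d\omega_*$ is $2-\frac23=\frac43$. The scalar product of this
vector with $\omega_*\times\nabla h$ is
\[
  (1-\cos\vartheta)\,e_1\cdot\nabla h
  +\sin\vartheta\cos\alpha\;e_3\cdot\nabla h ,
\]
and its mean over $\alpha$ is
\[
  \frac{1-\cos\vartheta}2\big(\cos\vartheta\,\partial_\vartheta F+\eta\big)
  -\frac{\sin^2\vartheta}2\,\partial_\vartheta F
  =z^2(\eta-\partial_\vartheta F).
\]
The mixed term in $\Gamma(Lf)$ is therefore
$\kappa\int_0^1(\eta-\partial_\vartheta F)\,dz$. As
$\partial_\vartheta=\frac12\sqrt{1-z^2}\,\partial_z$, an integration by
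parts gives $\int_0^1\partial_\vartheta F\,dz=\int_0^1z^2\eta\,dz$.
This proves \eqref{eq:e3}.

Inserting \eqref{eq:e1}--\eqref{eq:e3} in \eqref{eq:point} and using
Lemma~\ref{lem:Hardy}, we find
\begin{align*}
  D&\ge\frac{\kappa^2}{18}+\int_0^1\Big[\frac{3(1-z^2)}{4z^2}\,\eta^2
  -\kappa(1-z)\big(1+\tfrac23z\big)\eta\Big]\,dz\\
  &\ge\kappa^2\Big[\frac1{18}
  -\int_0^1\frac{z^2(1-z)(1+\frac23z)^2}{3(1+z)}\,dz\Big].
\end{align*}
On $[0,1]$ we have $(1+\frac23z)^2\le\frac32(1+z)$. The last integral
is thus at most $\frac12\int_0^1z^2(1-z)\,dz=\frac1{24}<\frac1{18}$.
This proves \eqref{eq:point} and Proposition~\ref{prop:sphere}, and
completes the proof of Theorem~\ref{thm:1}. \qed

\section{Proof of Theorem~\ref{thm:2}}\label{sec:4}
We shall only use that
\begin{equation}\label{eq:hyp}
  N-1\le Z/2\qquad\text{and}\qquad\varepsilon\ge Z^2/10 .
\end{equation}
Let us check the second condition. For $N=2$, the trial function
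$\exp(-\frac12(Z-\frac5{16})(|x_1|+|x_2|))$ gives
$E_2\le-\frac12(Z-\frac5{16})^2$. For $Z\ge2$ this implies
$\varepsilon/Z^2\ge\frac12(\frac{27}{32})^2-\frac14>\frac1{10}$. For
general $N$, multiply an approximate minimizer for $H_{N-1}$ by
$\exp(-\frac12(Z-N+1)|x|)$. Newton's theorem then gives
$\varepsilon\ge(Z-N+1)^2/4$, which is at least $Z^2/9$ if
$Z\ge3(N-1)$.

\subsection*{\bf A formula for $\rho''$.}
Fix $R>0$ and put
\[
  \zeta=ZR,\qquad w(x,\hx)=R\sum_{j=2}^N\Big|x-\frac{x_j}R\Big|^{-1},\qquad
  B=R^2(H_{N-1}-E_N).
\]
By \eqref{eq:hyp}, $w(\cdot,\hx)$ is the potential of a total charge
$(N-1)R\le\zeta/2$, and $B\ge\zeta^2/10$. The operator
\begin{equation}\label{eq:scaled}
  -\Delta_x-\frac\zeta{|x|}+w+B
\end{equation}
is non-negative and annihilates $\Psi(x,\hx)=\psi(Rx,\hx)$.

Let $\phi$ and $q$ be the traces of $\Psi$ and $\partial_r\Psi$ on
$|x|=1$. Norms and scalar products will be those of
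$\mathcal H=L^2(\Sp\times\R^{3N-3},d\omega\,d\hx)$, and expectation
values of $B$ are understood as quadratic forms. As $\psi\in W^{2,2}$,
the trace of $\psi$ on $|x|=R$ is a $C^1$ function of $R$ with values
in $\mathcal H$, and a continuous one with values in
$W^{1,2}(\Sp\times\R^{3N-3})$. We have $\rho(R)=N\|\phi\|^2$ and
$R\rho'(R)=2N\langle\phi,q\rangle$. The equation for $\Psi$ gives
\begin{equation}\label{eq:rho2}
\begin{split}
  C:=\frac{R^2\rho''(R)}{2N}={}&\|q\|^2-2\langle\phi,q\rangle+\|L\phi\|^2\\
  &-\zeta\|\phi\|^2+\langle\phi,w\phi\rangle+\langle\phi,B\phi\rangle,
\end{split}
\end{equation}
first for almost every $R$, and then for all $R$ by continuity.

\subsection*{\bf The terms containing $q$.}
Let $\phi_\ell$ be the component of $\phi$ of degree $\ell$ in
$\omega$. Put $\beta=\frac15$, $\xi=\phi-\beta\phi_1$, and
\[
  \Phi(r\,\cdot)=P_r\xi\quad(r<1),\qquad
  \Xi(r\,\cdot)=-\beta r^{-2}\phi_1\quad(r>1).
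\]
Let $Q_-$ and $Q_+$ be the parts of the quadratic form of
\eqref{eq:scaled} coming from $r<1$ and $r>1$, with the measure
$r^2dr\,d\omega\,d\hx$. The function equal to $\Phi-\Psi$ for $r<1$ and
to $\Xi$ for $r>1$ belongs to $W^{1,2}(\R^{3N})$, so
$Q_-(\Phi-\Psi)+Q_+(\Xi)\ge0$. By Green's formula this reads
\begin{equation}\label{eq:var}
  \langle\phi,q\rangle\le2\beta\langle\phi_1,q\rangle+Q_-(\Phi)+Q_+(\Xi).
\end{equation}

We have $(P_r\xi)^2\le P_r(\xi^2)$. By Lemma~\ref{lem:Coulomb} with
$s=1$, therefore,
$\langle P_r\xi,w(r\,\cdot)P_r\xi\rangle\le r^{-1}\langle\xi,w\xi\rangle$.
Hence
\begin{equation}\label{eq:Qin}
  Q_-(\Phi)\le\sum_{\ell\ge0}\Big[\Big(\ell-\frac\zeta{2\ell+2}\Big)\|\xi_\ell\|^2
  +\frac{\langle\xi_\ell,B\xi_\ell\rangle}{2\ell+3}\Big]
  +\frac12\langle\xi,w\xi\rangle .
\end{equation}
For fixed $\hx$ we have $\sup_\omega\phi_1^2\le3\int\phi_1^2\,d\omega$
and $\int w(r\omega,\hx)\,d\omega\le\zeta/(2r)$. So $w$ contributes at
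most $\frac34\zeta\beta^2\|\phi_1\|^2$ to $Q_+(\Xi)$, and
\begin{equation}\label{eq:Qout}
  Q_+(\Xi)\le\beta^2\Big[\Big(2+\frac\zeta4\Big)\|\phi_1\|^2
  +\langle\phi_1,B\phi_1\rangle\Big].
\end{equation}
Let $\kappa=\zeta/\sqrt{10}$. By Theorem~\ref{thm:1} and
\eqref{eq:hyp}, $\langle\phi,q\rangle\le-\kappa\|\phi\|^2$. Expanding
$\|q+\kappa\phi-2\beta\phi_1\|^2\ge0$, we deduce
\begin{equation}\label{eq:q}
  \|q\|^2-4\beta\langle\phi_1,q\rangle
  \ge\kappa^2\|\phi\|^2+4\beta(\kappa-\beta)\|\phi_1\|^2 .
\end{equation}

Insert \eqref{eq:var}--\eqref{eq:q} in \eqref{eq:rho2}. Every
$\langle\phi_\ell,B\phi_\ell\rangle$ then has a positive coefficient,
so we may replace $B$ by $\zeta^2/10$. We obtain
\begin{equation}\label{eq:C}
  C\ge\sum_{\ell\ge0}c_\ell\|\phi_\ell\|^2
  +\langle\phi,w\phi\rangle-\langle\xi,w\xi\rangle,
\end{equation}
where
\begin{align*}
  c_\ell&=\ell(\ell-1)-\frac{\ell\,\zeta}{\ell+1}
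  +\frac{4\ell+4}{2\ell+3}\,\frac{\zeta^2}{10}\qquad(\ell\ne1),\\
  c_1&=4\beta-10\beta^2
  -\Big(\frac12+\beta-\frac{4\beta}{\sqrt{10}}\Big)\zeta
  +\Big(2-\frac25(1-\beta)^2-2\beta^2\Big)\frac{\zeta^2}{10}.
\end{align*}
For $\ell\ge2$ the coefficient of $\zeta^2$ is at least $\frac6{35}$,
whence $c_\ell\ge\ell(\ell-1)-\frac{35}{24}\ell^2/(\ell+1)^2$. Thus
\begin{equation}\label{eq:cl}
\begin{gathered}
  c_0=\tfrac2{15}\zeta^2,\qquad c_1\ge0.4-0.45\,\zeta+0.166\,\zeta^2,\\
  c_\ell\ge\tfrac23\ell(\ell-1)\quad(\ell\ge2).
\end{gathered}
\end{equation}

\subsection*{\bf The remaining repulsion.}
Since $w\ge0$ and $2\beta>\beta^2$,
\[
  \langle\phi,w\phi\rangle-\langle\xi,w\xi\rangle
  \ge2\beta\sum_{\ell\ne1}\langle\phi_\ell,w\phi_1\rangle .
\]
For almost every $\hx$, the multipole expansion shows that the
component of $w$ of degree $n$ on the unit sphere has $L^2(\Sp)$-norm
at most $\frac\zeta2(2n+1)^{-1/2}$. The product $\phi_\ell\phi_1$
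contains only the degrees $\ell\pm1$, and
$\frac1{2\ell-1}+\frac1{2\ell+3}\le\frac1\ell$ for $\ell\ge2$. For such
$\ell$ we use again the bound on $\sup_\omega\phi_1^2$; for $\ell=0$ we
use that $\phi_0$ does not depend on $\omega$. This gives
\[
  |\langle\phi_\ell,w\phi_1\rangle|\le b_\ell\|\phi_\ell\|\,\|\phi_1\|,
  \qquad b_0^2=\frac{\zeta^2}{12},\qquad
  b_\ell^2=\frac{3\zeta^2}{4\ell}\quad(\ell\ge2).
\]
By \eqref{eq:cl} and $\sum_{\ell\ge2}\ell^{-2}(\ell-1)^{-1}=2-\pi^2/6$,
\[
  \beta^2\sum_{\ell\ne1}\frac{b_\ell^2}{c_\ell}
  \le\frac1{40}+\frac9{200}\Big(2-\frac{\pi^2}6\Big)\zeta^2
  \le0.025+0.016\,\zeta^2 .
\]
Completing squares in \eqref{eq:C}, we arrive at
\[
  C\ge\big(0.375-0.45\,\zeta+0.15\,\zeta^2\big)\|\phi_1\|^2
  \ge0.0375\,\|\phi_1\|^2 .
\]
So $C>0$ if $\phi_1\ne0$. If $\phi_1=0$, then \eqref{eq:C} gives
$C\ge c_0\|\phi_0\|^2$, which is positive because $\psi>0$. In both
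cases $\rho''(R)>0$. \qed

\appendix
\section{A Hardy inequality}\label{app:A}
We use the coordinates $(z,\alpha)$ of \eqref{eq:coord}, centred at
$\omega=e_3$.

\begin{lemma}\label{lem:Hardy}
Let $h\in C^\infty(\Sp)$ be real, with $h(e_3)=0$ and
$\nabla h(e_3)=0$. Let $\eta(z)\sin\vartheta\cos\alpha$ be the term
proportional to $\cos\alpha$ in its Fourier series. Then
\[
  \int k\,\Big(|\nabla h|^2-\frac32h^2\Big)\,d\omega_*
  \ge\int_0^1\frac{3(1-z^2)}{4z^2}\,\eta^2\,dz .
\]
\end{lemma}
\begin{proof}
The left side is a sum over the terms $F(z)\cos n\alpha$ and
$F(z)\sin n\alpha$ of the Fourier series. Each $F$ is bounded and is
$O(z^2)$ as $z\downarrow0$, and $F(1)=0$ if $n\ge1$. With
$A=(1-z^2)/(4z^2)$, such a term contributes $\frac12I_0$ if $n=0$, and
$\frac14I_n$ if $n\ge1$, where
\[
  I_n=\int_0^1\Big[AF'^2
  +\Big(\frac{n^2}{4z^2(1-z^2)}-\frac32\Big)\frac{F^2}{z^2}\Big]\,dz .
\]
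For any smooth $y>0$ on $(0,1)$, expanding $A(F'-Fy'/y)^2\ge0$ gives
\[
  AF'^2\ge\Big(\frac{Ay'}yF^2\Big)'-\frac{(Ay')'}y\,F^2 .
\]
For $y=z^3$ we have $-z^2(Ay')'/y=\frac32$, and $Ay'F^2/y$ vanishes at
both endpoints. Hence $I_n\ge0$ for all $n$. For $n=1$ we take instead
$y=z^2\sqrt{1-z^2}$, for which
\[
  -\frac{z^2(Ay')'}y=\frac32+\frac1{2z^2}-\frac1{4(1-z^2)} .
\]
The boundary terms vanish again, since $F(1)=0$. We obtain
$I_1\ge\frac34\int_0^1z^{-4}F^2\,dz$. The lemma follows on inserting
$F^2=4z^2(1-z^2)\eta^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHOM}
R. Ahlrichs, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, and
J. D. Morgan III, \emph{Bounds on the decay of electron densities with
screening}, Phys. Rev. A \textbf{23} (1981), 2106--2117.

\bibitem{ADG}
J. C. Angulo, J. S. Dehesa, and F. J. G\'alvez, \emph{Atomic-charge
convexity and the electron density at the nucleus}, Phys. Rev. A
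\textbf{42} (1990), 641--644.

\bibitem{AP}
P. W. Ayers and R. G. Parr, \emph{Sufficient condition for monotonic
electron density decay in many-electron systems}, Int. J. Quantum Chem.
\textbf{95} (2003), 877--881.

\bibitem{BE}
D. Bakry and M. \'Emery, \emph{Diffusions hypercontractives},
S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. \textbf{1123},
Springer, 1985, 177--206.

\bibitem{Ark}
S. Fournais, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, and
T. \O stergaard S\o rensen, \emph{Analyticity of the density of
electronic wavefunctions}, Ark. Mat. \textbf{42} (2004), 87--106.

\bibitem{FHS}
S. Fournais, M. Hoffmann-Ostenhof, and T. \O stergaard S\o rensen,
\emph{Third derivative of the one-electron density at the nucleus},
Ann. Henri Poincar\'e \textbf{9} (2008), 1387--1412;
arXiv:math-ph/0607004.

\bibitem{Goto1}
Y. Goto, \emph{Asymptotics of ground states for helium-like and bosonic
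atoms in a two-cluster region}, arXiv:2609.08257.

\bibitem{Goto2}
Y. Goto, \emph{Exponential lower bounds for the spherically averaged
density of atoms}, arXiv:2611.17969.

\bibitem{HH}
M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, \emph{``Schr\"odinger
inequalities'' and asymptotic behavior of the electron density of atoms
and molecules}, Phys. Rev. A \textbf{16} (1977), 1782--1785.

\bibitem{AHP}
M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, and T. \O stergaard
S\o rensen, \emph{Electron wavefunctions and densities for atoms},
Ann. Henri Poincar\'e \textbf{2} (2001), 77--100.

\bibitem{ISV}
C. Imbert, L. Silvestre, and C. Villani, \emph{On the monotonicity of
the Fisher information for the Boltzmann equation}, arXiv:2409.01183.

\bibitem{Kato}
T. Kato, \emph{On the eigenfunctions of many-particle systems in
quantum mechanics}, Comm. Pure Appl. Math. \textbf{10} (1957), 151--177.

\bibitem{March}
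N. H. March, \emph{Spatially dependent generalization of Kato's theorem
for atomic closed shells in a bare Coulomb field}, Phys. Rev. A
\textbf{33} (1986), 88--89.

\bibitem{RS}
M. Reed and B. Simon, \emph{Methods of modern mathematical physics IV:
Analysis of operators}, Academic Press, 1978.

\bibitem{WPS}
H. Weinstein, P. Politzer, and S. Srebrenik, \emph{A misconception
concerning the electronic density distribution of an atom}, Theoret.
Chim. Acta \textbf{38} (1975), 159--163.

\end{thebibliography}

\end{document}
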